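# Minimal surfaces in $\mathbb{RP}^3$ and minimal fillings of a great circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closed surfaces that embed minimally in round $\mathbb{RP}^3$. They are all those that embed topologically, except the sphere and the connected sum of three projective planes. The second exception follows from a sharp bound: the Gauss map of an embedded minimal surface of genus $g\ge1$ in $S^3$ has multiplicity at most $g$.

We also study embedded non-orientable minimal surfaces bounded by a great circle. Except for Möbius bands, their genus is at least the absolute value of their Euler number. This rules out the extremal surfaces left open by Bernstein and Ketover. Finally, we realize all the genera missing from their work except $2$, $3$ and $5$.

## 1. Introduction

Compact surfaces are connected unless stated otherwise. We write $N_h$ for the connected sum of $h$ projective planes, and

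$$S^3=\{(z,w)\in\mathbb C^2:|z|^2+|w|^2=1\},\qquad C=\{w=0\},\qquad C^*=\{z=0\}.$$

### 1.1 The realization problem in $\mathbb{RP}^3$

Which closed surfaces embed minimally in a given space? Lawson [L] answered this for $S^3$, and Manzano, Plehnert and Torralbo [MPT] for $S^2\times S^1$. Karpukhin, Kusner, McGrath and Stern [KKMS] recently completed the answer for $S^4$. We answer it for $\mathbb{RP}^3$.

**Theorem A.** *A closed surface embeds minimally in round $\mathbb{RP}^3$ if and only if it is orientable of genus at least $1$, or it is $N_h$ with $h$ odd and $h\neq3$. In particular, $S^3$ contains an antipodally symmetric closed embedded minimal surface of genus $g$ if and only if $g\ne2$.*

Here is what was known. Bredon and Wood [BW] showed that $N_h$ embeds smoothly in $\mathbb{RP}^3$ exactly when $h$ is odd. Quotients of Lawson's surfaces give every positive orientable genus, and $N_h$ for $h\equiv1\pmod 4$. For $h\equiv 3\pmod4$, the self-dual genus six surface of [KPS] and the genus $2n$ surfaces of Schulz and Wiygul [SW] with $n$ odd appear to be antipodally symmetric as well. I therefore claim no novelty for existence in the round metric.

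The new part of Theorem A is the exclusion of $N_3$. It would follow from the conjectured uniqueness of Lawson's genus two surface, but to my knowledge that is known only under extra hypotheses, such as dihedral symmetry [G2]. We deduce the exclusion from a general inequality.

Let $\Sigma\subset S^3$ be a closed embedded minimal surface of genus $g\geq1$, with unit normal $\nu:\Sigma\to S^3$. Let $d(p)\ge2$ be the vanishing order at $p$ of the function $\langle\,\cdot\,,\nu(p)\rangle$ on $\Sigma$. Its Hessian at $p$ is the second fundamental form, so $d(p)\geq3$ exactly at umbilics.

**Theorem B.** *For every $a\in S^3$,*

$$\sum_{\nu(p)=a}\bigl(d(p)-1\bigr)\le g.$$

For $g=1$ this is Ros's theorem that the Gauss map of an embedded minimal torus is injective [R1]. The bound is sharp for every $g$, since Lawson's surface $\xi_{g,1}$ contains $g+1$ great circles through one point.

For existence we give a uniform argument that also covers non-round metrics, including all Berger metrics.

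**Proposition C.** *Give $\mathbb{RP}^3$ any metric invariant under the maps $(z,w)\mapsto(e^{is}z,e^{it}w)$. Then $N_h$ embeds minimally for every odd $h\ge5$.*

### 1.2 Fillings of a great circle

A *filling* is a compact minimal surface $\Sigma\subset S^3$, smoothly embedded up to the boundary, with $\partial\Sigma=C$. Cones over fillings model boundary singularities of minimal hypersurfaces in $\mathbb R^4$. The inward conormal of a filling has the form $(0,\eta)$ with $\eta:C\to S^1$. Its *Euler number* is $e=\deg\eta$.

Orientable fillings are hemispheres [HS]. A non-orientable filling has genus $g=1-\chi(\Sigma)$. The theorems of Whitney and Massey (see [BK, §5]) give the topological restrictions

$$g\ge |e|/2,\qquad e\equiv 2g \pmod 4. \tag{1}$$

Lawson found a Möbius band with $|e|=2$. Bernstein and Ketover [BK] recently constructed fillings with $g=mk+1$ and $e=2(k+1)$, for all $k\ge1$ and all odd $m\geq3$. Thus every genus not of the form $2^j+1$ occurs. They ask which pairs $(g,e)$ are realized. In particular, they leave open the genera $2^j+1$ and the extremal cases $g=|e|/2\geq 2$.

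**Theorem D.**

1. *Every non-orientable filling of genus $g\ge2$ satisfies $g\ge|e|$.*
2. *For all odd integers $k,l$ with $k\ge3$ and $|l|\ge3$, there is a non-orientable filling with $g=|kl-1|+1$ and $|e|=2k$.*

Part 1 settles the extremal cases: none occurs. Together with (1) and [BK], it shows that the genera occurring with $|e|=4$ are exactly the even numbers $g\geq4$. It also shows that the least genus with $|e|=6$ is $7$.

In part 2, take $k=3$ and $l=(1-(-2)^j)/3$ with $j\geq3$. This gives genus $2^j+1$. Hence **every non-orientable genus other than $2$, $3$ and $5$ is realized**. I do not decide these three cases. By part 1 and (1), they would require $e=0$, $|e|=2$ and $|e|=2$, respectively.

### 1.3 Method

The obstruction in [MPT], itself inspired by [R2], combines a Frankel-type intersection principle with a count. One passes to a two-sided cover, cuts the surface along totally geodesic slices, and adds up the Euler characteristics of the pieces. Their slices are transverse, and the result is a parity condition. We cut along *tangent* slices, and the count becomes an inequality.

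Parity also drives Proposition C. Theorem D(2) uses Plateau solutions and Schwarz reflection, with helicoidal barriers as in [BK].

## 2. Cutting along a great sphere

Let $M\subset S^3$ be an embedded minimal surface without boundary, not necessarily complete. For $a\in S^3$, put $f=\langle\,\cdot\,,a\rangle$. Then $\Delta f=-2f$ on $M$.

We use the standard description of nodal sets [Ch]. Near a zero of finite order $d$, the zero set consists of $2d$ arcs leaving the point at equal angles, and $f$ alternates in sign between them. Zeros with $d\geq2$ are isolated, and we call them *vertices*. They are exactly the points where the unit normal is $\pm a$.

For closed surfaces, the next lemma is Ros's two-piece property [R1]; see also [NZ]. We need it for surfaces with boundary, so we give a proof. It is a Frankel-type argument for the hyperbolic distance of the hemisphere, using a reflection as in Brendle's two-point method [Br].

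**Lemma 1.** *At most one component of $\{f>0\}\subset M$ has compact closure in $M$.*

*Proof.* Suppose $\Omega_1$ and $\Omega_2$ are two such components. On $\Omega_1\times\Omega_2$ define

$$\Phi_\delta(x,y)=\frac{1-\langle x,y\rangle}{(f(x)+\delta)(f(y)+\delta)},\qquad \delta\ge0 .$$

*Step 1: a local minimum.* We claim that $\Phi_0(x_j,y_j)\to\infty$ whenever $(x_j,y_j)\to(p,q)$ with $f(p)f(q)=0$. This is clear if $p\ne q$.

If $p=q$, then $df_p=0$, since otherwise $\{f>0\}$ would be connected near $p$. For large $j$, the short geodesic of $M$ from $x_j$ to $y_j$ has length at most $2|x_j-y_j|$ and contains a zero of $f$. So $f(x_j)$ and $f(y_j)$ are both $o(|x_j-y_j|)$. The numerator of $\Phi_0$ is $|x_j-y_j|^2/2$, and the claim follows.

Thus $K=\{\Phi_0\le\inf\Phi_0+1\}$ is compact, and $\Phi_\delta\to\Phi_0$ uniformly on $K$. For small $\delta\in(0,1)$, the function $\Phi_\delta$ therefore has a local minimum at some point $(x,y)$. Put $c=\Phi_\delta(x,y)>0$ and $h=f+\delta$, and define

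$$Z(p,q)=1-\langle p,q\rangle-c\,h(p)h(q),\qquad p,q\in S^3 .$$

On $M\times M$, the function $Z$ has a local minimum at $(x,y)$, with value $0$.

*Step 2: the tangent planes.* Put $b=x+c\,h(x)a$. The first derivative conditions are

$$\langle v,y\rangle=-c\,h(y)\langle v,a\rangle\quad\text{for } v\in T_xM,\qquad\qquad b\perp T_yM. \tag{2}$$

If $b=\lambda y$, then $Z(x,q)=\lambda(1-\langle y,q\rangle)$ does not change sign on $S^3$. But $Z(x,x)<0$, while $Z(x,q)>0$ wherever $h(q)=0$. So $b$ and $y$ are independent, and $T_yM=\{y,b\}^\perp$.

Let $R$ be the reflection of $\mathbb R^4$ that exchanges $x$ and $y$. For $v\in T_xM$, equation (2) and $Z(x,y)=0$ give

$$Rv=v+\frac{\langle v,y\rangle}{1-\langle x,y\rangle}(x-y)=v-\frac{\langle v,a\rangle}{h(x)}(x-y).$$

Consequently

$$\langle Rv,y\rangle=0,\qquad \langle Rv,x\rangle=-c\,h(y)\langle v,a\rangle,\qquad \langle Rv,a\rangle=\frac{h(y)}{h(x)}\langle v,a\rangle .$$

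Hence $Rv\perp b$, so $Rv\in T_yM$. The mixed second derivative of $Z$ in the directions $v$ and $Rv$ is

$$-\langle v,Rv\rangle-c\langle v,a\rangle\langle Rv,a\rangle=-|v|^2 .$$

*Step 3: the contradiction.* At $(x,y)$, the Laplacian of $Z$ in the first variable is

$$2\langle x,y\rangle+2c\,f(x)h(y)=2-2c\delta\,h(y).$$

In the second variable it is $2-2c\delta\,h(x)$. Let $v_1,v_2$ be an orthonormal basis of $T_xM$, and put $V_i=(v_i,Rv_i)$. Then

$$\sum_{i=1}^2\operatorname{Hess}Z(V_i,V_i)=-2c\delta\,\bigl(h(x)+h(y)\bigr)<0 .$$

This is impossible at a local minimum. ∎

## 3. The Gauss map and the exclusion of $N_3$

**Proof of Theorem B.** We may assume that $\nu^{-1}(a)$ is nonempty. Let $m$ be the sum in the statement. Let $S=S^3\cap a^\perp$, and let $\Gamma=\Sigma\cap S$ be the zero set of $f=\langle\,\cdot\,,a\rangle$.

Since $g\ge1$, the function $f$ does not vanish identically. So $\Gamma$ is a finite graph, possibly with circle components. By Lemma 1 applied to $\pm a$, both $\{f>0\}$ and $\{f<0\}$ are connected.

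Orient $\Sigma$ by $\nu$ and $S$ by $a$. The nearest-point projection $\pi:S^3\setminus\{\pm a\}\to S$ fixes $\Gamma$ pointwise. Near each vertex, $\Sigma$ is a graph over $S$. There $\pi|_\Sigma$ preserves orientation if $\nu=a$, and reverses it if $\nu=-a$.

We first remove the vertices with $\nu=-a$. At such a vertex, of order $d$, add a small disc about the vertex to the positive set. This cuts the tips off the $d$ negative sectors, and replaces the vertex by $d$ disjoint arcs. The positive and negative sets both remain connected. Their common frontier is now a graph $\Gamma'\subset\Sigma$ with three properties.

* $\Sigma\setminus\Gamma'$ has two components.
* The vertices of $\Gamma'$ are the points $p\in\nu^{-1}(a)$, with degrees $2d(p)$. Hence $\chi(\Gamma')=-m$.
* $\pi$ embeds $\Gamma'$ in $S$ and preserves the cyclic order of the edges at every vertex.

For the last property, note that all changes were made where $\Sigma$ is a graph over $S$.

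A regular neighbourhood of a graph in an oriented surface is determined, up to homeomorphism, by the cyclic orders at the vertices. So a closed regular neighbourhood $U$ of $\Gamma'$ in $\Sigma$ is homeomorphic to a subsurface of the sphere $S$.

Suppose $U$ has $c\geq1$ components and $s$ boundary circles. Then $-m=\chi(U)=2c-s$, so $s\ge m+2$. The closure of $\Sigma\setminus U$ has two components and $s$ boundary circles, so its Euler characteristic is at most $4-s$. Therefore

$$2-2g\le -m+(4-s)\le 2-2m .\qquad ∎$$

**Corollary 2.** *$N_3$ does not embed minimally in round $\mathbb{RP}^3$.*

*Proof.* Suppose it does, and let $\Sigma\subset S^3$ be its preimage. Closed surfaces embedded in $S^3$ are orientable. So $\Sigma$ is the orientation cover of $N_3$: it has genus two, and $-I$ reverses its orientation.

Since $-I$ preserves the orientation of $S^3$, its differential takes $\nu(p)$ to $-\nu(-p)$. Thus $\nu(-p)=\nu(p)$ as vectors of $\mathbb R^4$.

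Since $\chi(\Sigma)\neq0$, the principal directions cannot form a line field on all of $\Sigma$. So there is an umbilic $p$, and then $-p$ is an umbilic too. For $a=\nu(p)$, Theorem B gives

$$4\le (d(p)-1)+(d(-p)-1)\le 2,$$

a contradiction. ∎

## 4. Existence in $\mathbb{RP}^3$

We minimize area among copies of $N_3$ in a lens space covered by $\mathbb{RP}^3$. We use the following form of the theorem of Meeks, Simon and Yau [MSY, Theorem 1 and Remark 3.27]. It is applied to projective planes in the same way in [BBEN, Proposition 5].

> Let $Y_j$ be an area-minimizing sequence in an isotopy class of closed embedded surfaces in a closed Riemannian three-manifold, and suppose the infimum of area is positive. Then there are disjoint closed embedded minimal surfaces $\Sigma_1,\dots,\Sigma_r$ with the following property. Along a subsequence, finitely many surgeries along discs turn $Y_j$ into a surface isotopic to a disjoint union of some of the $\Sigma_i$, boundaries of tubular neighbourhoods of the $\Sigma_i$, and a remainder whose area tends to $0$.

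**Lemma 3.** *Let $L$ be a closed orientable Riemannian three-manifold that contains an embedded $N_3$ but no embedded projective plane. Then $L$ contains an embedded minimal $N_3$.*

*Proof.* A closed non-orientable surface in $L$ is one-sided, so it is nonzero in $H_2(L;\mathbb Z_2)$. By the isoperimetric inequality, the areas of such surfaces have a positive lower bound. Apply the quoted theorem to the isotopy class of the given $N_3$.

Surgery preserves the parity of $\chi$ and does not increase $\dim H_1(\,\cdot\,;\mathbb Z_2)$. So after the surgeries, some component has odd Euler characteristic at least $-1$. It is not a projective plane, so it is $N_3$.

For large $j$ this component does not lie in the remainder, by the area bound. It does not lie in the boundary of a tubular neighbourhood, since that boundary is orientable. Hence it is one of the $\Sigma_i$. ∎

From now on we use the coordinates

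$$X(\theta,\varphi,r)=(e^{i\theta}\cos r,\ e^{i\varphi}\sin r),\qquad 0\le r\le\pi/2 .$$

Fixing $(\theta,\varphi)$ gives a geodesic from $C$ to $C^*$, which we call a *radial arc*.

**Proof of Proposition C.** Put $k=h-2\ge3$. Let $q$ be whichever of $(k-1)/2$ and $(3k-1)/2$ is odd. Then $2q+1\equiv k\pmod{2k}$, so $\gcd(q,2k)=1$. The map

$$T(z,w)=(e^{i\pi q/k}z,\ e^{i\pi/k}w)$$

generates a free action of $\mathbb Z_{2k}$ on $S^3$, and $T^k=-I$. The given metric descends to $L=S^3/\langle T\rangle$, and $\mathbb{RP}^3\to L$ is a regular Riemannian covering of degree $k$.

*$L$ contains no projective plane.* Otherwise $\mathbb{RP}^3$ would be a connected summand of $L$. Then $\mathbb Z_2$ would be a free factor of $\mathbb Z_{2k}$, which is false.

*$L$ contains $N_3$.* This follows from [BW], but here is a direct proof. Let $F=\operatorname{Re}(z^2w+w^k)$ and $Y=S^3\cap\{F=0\}$. Since $F\circ T=-F$, the set $Y$ is $T$-invariant.

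Along $C$ we have $dF=\operatorname{Re}(z^2dw)\neq0$. On $C^*$ we have $F=\cos k\varphi$, which has $2k$ simple zeros. Elsewhere $Y$ is given by

$$\cos(2\theta+\varphi)+\psi(r)\cos k\varphi=0,\qquad \psi(r)=\frac{\sin^{k-1}r}{\cos^2r},$$

and $\psi:(0,\pi/2)\to(0,\infty)$ is a diffeomorphism. At a solution, the $r$-derivative of the left side is nonzero if $\cos k\varphi\ne0$, and the $\theta$-derivative is nonzero otherwise. So $Y$ is smooth.

The zeros of the two cosines cut the $(\theta,\varphi)$-torus into $8k$ parallelograms with $8k$ vertices. Thus $Y$ is the disjoint union of:

* the circle $C$ and $2k$ points of $C^*$;
* $8k$ open radial arcs;
* $4k$ open discs, which are graphs over the parallelograms where the cosines have opposite signs.

Every piece is joined to $C$, so $Y$ is connected. Also $\chi(Y)=2k-8k+4k=-2k$. Hence $Y/\langle T\rangle$ has Euler characteristic $-1$, and is $N_3$.

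*Lifting.* By Lemma 3, $L$ contains an embedded minimal $N_3$. Its preimage in $\mathbb{RP}^3$ is embedded and minimal, with Euler characteristic $-k$. The deck group permutes its components transitively, so each has odd Euler characteristic and is one-sided.

Each component therefore represents the generator of $H_2(\mathbb{RP}^3;\mathbb Z_2)$. This class has nonzero self-intersection, so two such surfaces cannot be disjoint. The preimage is thus connected, and it is $N_{k+2}=N_h$. ∎

**Proof of Theorem A.** An embedded minimal sphere would lift to two disjoint closed minimal surfaces in $S^3$, contradicting Frankel's theorem [F]. Even $h$ is excluded by [BW], and $h=3$ by Corollary 2.

A totally geodesic projective plane gives $h=1$, and Proposition C gives every odd $h\ge5$.

For $\gamma\geq1$, Lawson's surface $\xi_{2\gamma-1,1}$ has genus $2\gamma-1$. It is invariant under $(z,w)\mapsto(e^{i\pi/\gamma}z,w)$ and $(z,w)\mapsto(z,-w)$, hence under $-I$. Its quotient has even Euler characteristic $2-2\gamma$. By [BW] the quotient is orientable, so it has genus $\gamma$.

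The last assertion of the theorem follows by lifting to $S^3$. ∎

## 5. The genus bound for fillings

**Proof of Theorem D(1).** We may assume $e\ne0$. By Schwarz reflection across $C$, the filling $\Sigma$ extends to a minimal immersion of its double. This immersion is injective on the compact set $\Sigma$, so it embeds an open neighbourhood $M$ of $\Sigma$.

For $t\in\mathbb R$, put $f_t=\operatorname{Im}(e^{-it}w)$. This function vanishes on $C$, and its conormal derivative there is $\operatorname{Im}(e^{-it}\eta)$. Since $\eta$ is onto, $f_t\not\equiv0$. So $\Gamma_t=\Sigma\cap\{f_t=0\}$ is a finite graph containing $C$.

Each component of $\Sigma\setminus\Gamma_t$ is a component of $\{\pm f_t>0\}\subset M$ with compact closure. By Lemma 1 there are at most two of them. Each has Euler characteristic at most $1$, so

$$\chi(\Sigma)\le\chi(\Gamma_t)+2. \tag{3}$$

An interior vertex of order $d$ has degree $2d$ in $\Gamma_t$. A vertex of order $d$ on $C$ has degree $d+1$. The vertices on $C$ are the points where $\eta=\pm e^{it}$, and there are at least $2|e|$ of them. Therefore

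$$\chi(\Gamma_t)=-\sum_{\text{interior}}(d-1)-\frac12\sum_{\text{on }C}(d-1)\le-|e| . \tag{4}$$

Together, (3) and (4) give $g\ge|e|-1$.

Suppose that $g=|e|-1$. Then equality holds in (4) for every $t$. So no $f_t$ has an interior vertex, and every vertex on $C$ has order exactly two.

Consider $\varphi=\arg w$ on the interior of $\Sigma$. Near $C$, write $w=\rho u$, where $\rho$ is the distance to $C$ in $\Sigma$. Then $u$ is smooth and $u|_C=\eta$. So $\varphi$ extends to a smooth map $\Sigma\to\mathbb R/2\pi\mathbb Z$.

An interior critical point $p$ of $\varphi$ would be a vertex of $f_{\varphi(p)}$, so there is none.

Now let $p\in C$ and $t=\varphi(p)$, and let $\tau$ be a unit tangent to $C$ at $p$. The Hessian of $f_t$ at $p$ is trace-free and nonzero. It vanishes on $(\tau,\tau)$, because $f_t=0$ on $C$. Hence its mixed entry, which is $d\varphi(\tau)$, is nonzero.

Thus $\varphi$ is a submersion on both $\Sigma$ and $\partial\Sigma$. So $\Sigma$ fibres over the circle, and $\chi(\Sigma)=0$. This contradicts $g\ge2$. ∎

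## 6. New fillings

We use the following theorem of Meeks and Yau [MY1, MY2].

> Let $W$ be a compact three-ball in a Riemannian three-manifold, bounded by finitely many smooth minimal faces that meet at interior angles at most $\pi$. Every piecewise smooth Jordan curve in $\partial W$ bounds a disc of least area in $W$. Any such disc is minimal and embedded, and either lies in $\partial W$ or has its interior in the interior of $W$. Two such discs with the same boundary coincide or have disjoint interiors.

Translations and point reflections of the $(\theta,\varphi)$-plane induce isometries of $S^3$. The reflection in a point induces the half-turn about the radial arc over that point. The radial arcs over a straight line sweep out a helicoid. It is minimal, because it is invariant under the half-turn about each ruling.

**Proof of Theorem D(2).** Put $n=|kl-1|$ and

$$\alpha=k\theta-\frac{\varphi}{2},\qquad \beta=\theta-\frac{l\varphi}{2}.$$

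Then

$$\theta=\frac{l\alpha-\beta}{kl-1},\qquad \varphi=\frac{2(\alpha-k\beta)}{kl-1}. \tag{5}$$

*Step 1: a checkerboard.* The lines $\alpha\in\pi\mathbb Z$ and $\beta\in\pi\mathbb Z$ tile the plane by parallelograms. We call their sides $\alpha$-edges and $\beta$-edges, respectively. Colour a cell black if $\sin\alpha\sin\beta>0$ in its interior.

Since $k$ and $l$ are odd, the colouring is preserved by the translations $(\pi,0)$ and $(0,2\pi)$ of $(\theta,\varphi)$. So it descends to the torus $\mathbb R^2/2\pi\mathbb Z^2$. Each cell has area $2\pi^2/n$, so the torus has $2n$ grid points and $n$ black cells.

Let $P=\{0\le\alpha,\beta\le\pi\}$. The definitions and (5) give the following facts.

* (a) No edge of $P$ is parallel to a coordinate axis.
* (b) $P$ has $\theta$-width $(|l|+1)\pi/n\le\pi/2$ and $\varphi$-width $2(k+1)\pi/n\le\pi$. In particular, it embeds in the torus.
* (c) Its two $\alpha$-edges have disjoint $\theta$-ranges, and its two $\beta$-edges have disjoint $\varphi$-ranges.
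* (d) Its sections with $\theta$ fixed have length at most $2\pi/|l|<\pi$. Its sections with $\varphi$ fixed have length at most $\pi/k<\pi$.

*Step 2: a minimal octagon.* The set $W=X(P\times[0,\pi/2])$ is a three-ball. By (a) and (b), it is bounded by four smooth helicoidal quadrilaterals, one over each edge of $P$.

Along the open radial arcs over the corners of $P$, the interior angles of $W$ are less than $\pi$, because $P$ is convex. Along $C$ and $C^*$, the interior angles are the section lengths in (d). So the Meeks–Yau theorem applies to $W$.

Let $\Lambda\subset\partial W$ be the union of the four radial arcs over the corners, the images in $C$ of the two $\alpha$-edges, and the images in $C^*$ of the two $\beta$-edges. By (c), $\Lambda$ is a Jordan curve. It is a geodesic octagon with right angles. Let $D$ be a least-area disc in $W$ spanning it.

The curve $\Lambda$ divides $\partial W$ into two discs. One, $D_\alpha$, consists of the two faces over the $\alpha$-edges and has a crease along $C^*$. The other has a crease along $C$. Neither is a minimal disc, so the interior of $D$ lies in the interior of $W$.

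Let $\iota$ be the half-turn induced by the reflection in the centre of $P$. It preserves $W$, $\Lambda$ and $D_\alpha$. If $\iota D\ne D$, the two discs have disjoint interiors. The regions that they bound together with $D_\alpha$ are then strictly nested. These regions are congruent, which is impossible. Hence $\iota D=D$.

*Step 3: assembling the surface.* The translations and point reflections that preserve the colouring act transitively on the black cells of the plane. The only nontrivial one that preserves $P$ is its central reflection. So each black cell of the torus carries a well-defined copy of $D$. Let $\Sigma$ be the union of these $n$ copies. They meet only along their boundaries.

The set $\Sigma$ is invariant under the half-turns about the radial arcs over grid points. It is also invariant under the half-turn about $C^*$, which is induced by the translation $(\pi,0)$.

On the torus, the $\alpha$-edges form the curve $\varphi\equiv2k\theta \pmod{2\pi}$, which maps bijectively to $C$. The $\beta$-edges form the curve $\theta\equiv l\varphi/2\pmod\pi$, which maps two-to-one to $C^*$. Each edge borders one black cell, and each grid point lies on two. It follows that:

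* each open side on $C$ belongs to one disc;
* each other open side belongs to two discs, exchanged by the half-turn about that side;
* two discs meet at each corner on $C$, and four at each corner on $C^*$, related by these half-turns.

By boundary regularity and Schwarz reflection, $D$ extends as a possibly branched minimal surface across its sides and around its right-angled corners, as in [L, §§3–4]. At a branch point on $\Lambda$, the tangent cone of $D$ would contain a planar sector of angle at least $3\pi/2$. But at every point of $\Lambda$, the tangent cone of $W$ lies in a convex wedge of angle less than $\pi$. Such a wedge contains no such sector, so there are no branch points.

Thus $\Sigma$ is a smooth embedded minimal surface with boundary $C$. It is connected, since every disc meets $C$.

*Step 4: its topology.* The surface $\Sigma$ consists of the circles $C$ and $C^*$, together with $2n$ open radial arcs and $n$ open discs. So $\chi(\Sigma)=-n$.

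At $(e^{i\theta},0)\in C$, the conormal points into an adjacent copy of $W$. By (d), $\arg\eta$ differs from $2k\theta$ by at most $2\pi/3$. Hence $|e|=2k$.

The number $e$ is, up to sign, the linking number of $C$ with its push-off into $\Sigma$. That linking number vanishes for an orientable spanning surface. So $\Sigma$ is non-orientable, of genus $n+1$. ∎
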